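\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\OK}{\mathcal{O}_K}
\newcommand{\epsi}{\varepsilon}
\newcommand{\rd}{\operatorname{rd}}

\title{A Remak inequality uniform in the degree and small regulators}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a number field of degree $n$ and unit rank $r$ has regulator at least $c^n(\log\rd)^{r-\rho}$, where $\rd$ is the root discriminant, $\rho$ is the largest unit rank of a proper subfield and $c>0$ is absolute. This gains a factor $n^r e^{-O(n)}$ over the known inequalities and removes their restriction to large root discriminants. For primitive fields it is optimal up to the value of $c$, in every signature. It follows that a family of totally real fields has regulators at most exponential in the degree if and only if its root discriminants are bounded. We also extend Friedman's analytic lower bound to large discriminants, and thereby complete the table of smallest regulators in degree $8$.
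\end{abstract}

\maketitle

\section{Introduction}
The classification of number fields with small regulator rests on a theorem of Remak~\cite{Re}: if CM fields are excluded and the degree is fixed, a bound for the regulator implies a bound for the discriminant. How strong this implication really is, and what remains of it when the degree grows, are the questions addressed in this paper.

Let $K\neq\Q$ have degree $n$, signature $(r_1,r_2)$, discriminant $d_K$, regulator $R_K$ and $w_K$ roots of unity. Let $r=r(K)$ be its unit rank and $\rho$ the largest unit rank of a proper subfield. We call $K$ \emph{primitive} if $\Q$ is its only proper subfield, and we set
\[
\rd_K=|d_K|^{1/n},\qquad L_K=\log\rd_K .
\]
Remak's theorem was made quantitative for all fields by Silverman~\cite{Si} and improved by Friedman~\cite{Fr}. The most recent form is due to Akhtari and Vaaler~\cite{AV}: if $K$ is not CM, $n\geq3$ and $\rd_K>n$, then
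\begin{equation}\label{known}
R_K\geq\frac{(2r)!}{(r!)^3}\Big(\frac{\log\log n}{2\log n}\Big)^{3\rho}\Big(\frac{L_K-\log n}{4}\Big)^{r-\rho}.
\end{equation}
This inequality has two weaknesses.
\begin{itemize}
\item The term $\log n$ makes it void for $\rd_K\leq n$. Pohst's inequality~\cite{Po,BM1} reduces this term for totally real fields, and Battistoni and Molteni~\cite{BM2} reduced it for fields of degree at most $9$ with one complex place.
\item The first factor is $r^{-r}e^{O(r)}$. Hence, even for primitive fields, the bound exceeds $1$ only when $L_K$ is at least of the order of $n$. No refinement of Pohst's inequality affects this.
\end{itemize}
Our main result removes both.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ such that every number field $K\ne\Q$ has a chain of subfields $\Q=K_0\subsetneq\dots\subsetneq K_h=K$ with
\[
R_K\geq c^n\prod_{i=1}^h L_{K_i}^{\,r(K_i)-r(K_{i-1})}.
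\]
Moreover $R_K\geq c^nL_K^{\,r-\rho}$ for every $K$, and $R_K\geq(cL_K)^r$ if $K$ is primitive.
\end{theorem}

The earlier proofs bound $d_K$ by means of a few short units. We count all short units instead. For $m\geq0$ put
\[
U_K(m)=\{\epsi\in\OK^*:\ e^{-m}\leq|\sigma\epsi|\leq e^m\text{ for every embedding }\sigma\}.
\]

\begin{theorem}\label{units}
There is an absolute constant $C$ such that every $K\neq\Q$ has a proper subfield $F$ for which $U_K(L_K)$ is covered by at most $C^n$ sets $\epsi\,U_F(L_K)$ with $\epsi\in\OK^*$. In particular, a primitive field has at most $2C^n$ units whose conjugates all lie between $\rd_K^{-1}$ and $\rd_K$ in absolute value.
\end{theorem}

For primitive fields nothing but the constant can be improved in Theorem~\ref{main}.

\begin{theorem}\label{sharp}
In every signature with $r\geq1$ there are infinitely many primitive fields with $R_K\leq(9L_K)^r$.
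\end{theorem}

Fields of bounded root discriminant have $R_K\leq B^n$ for some constant $B$. This fact is an ingredient of the recent disproof of the sum-product conjecture over $\R$~\cite{BSSZ}. Theorem~\ref{main} gives the converse, which is Remak's finiteness theorem for unbounded degree. The exceptions are fields which are nearly CM.

\begin{corollary}\label{structure}
For every $B\geq 1$ there is $B'$ with the following property. If $R_K\leq B^n$, then either $\rd_K\leq B'$, or $K$ is a quadratic extension of a field $F$ with $\rd_F\leq B'$, and at most $B'n/\log L_K$ archimedean places of $F$ split in $K$.
\end{corollary}

\begin{corollary}\label{equiv}
In a family of fields which are totally real or have no subfield of index $2$, the numbers $R_K^{1/n}$ are bounded if and only if the numbers $\rd_K$ are bounded.
\end{corollary}

We then turn to small degrees. The smallest regulator is known in every signature of degree at most $7$ and in the signatures $(8,0)$, $(0,4)$, $(9,0)$, by work of Astudillo, Diaz y Diaz and Friedman~\cite{ADF} and of Friedman and Ramirez-Raposo~\cite{FR}. Signature $(6,1)$ was settled in~\cite{BM2}. In the other signatures of degree $8$, and in signature $(7,1)$, the method breaks down because Friedman's analytic lower bound for $R_K$ becomes negative before Remak's bound for $d_K$ is reached (see~\cite{B3,BM2}). A better analytic bound is asked for at the end of~\cite{BM2}. We provide one in Proposition~\ref{analytic}, and it gives the following result without any Pohst-type inequality.

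\begin{theorem}\label{small}
In each of the following signatures, $R_K\leq R_0$ implies $|d_K|\leq d_0$.
\[
\begin{array}{c|cccccc}
(r_1,r_2)&(2,3)&(4,2)&(1,4)&(3,3)&(5,2)&(7,1)\\ \hline
R_0&0.9&2.5&0.74&2.1&6.3&18.1\\
d_0&5726300&20829049&39657561&146723910&6.1\cdot10^8&2.3\cdot10^9
\end{array}
\]
\end{theorem}

In the first four columns, $d_0$ is the bound up to which Battistoni~\cite{B1,B2} listed all fields.

\begin{corollary}\label{octic}
The smallest regulator is $0.83140\ldots$ in signature $(2,3)$ and $2.29779\ldots$ in signature $(4,2)$. In both cases it is attained by the field of minimum discriminant. Thus the smallest regulator is known in every signature of degree at most $8$.
\end{corollary}

The corollaries are deduced in Section~\ref{sCor}, and the results we quote are collected in Section~\ref{sRec}. Section~\ref{sFil} studies how multiplication acts on the canonical filtration of $\OK$, which leads to Theorems~\ref{main} and~\ref{units} in Section~\ref{sMain}. Theorems~\ref{sharp} and~\ref{small} are proved in Sections~\ref{sSharp} and~\ref{sSmall}. Section~\ref{sNum} justifies the numerical values, and Section~\ref{sFin} discusses what is left open. The letter $C$ denotes positive absolute constants which may change from line to line.

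\section{Proof of the corollaries}\label{sCor}
We use that $2L_F\geq\log3>1$ for every $F\neq\Q$, and that $L_F\leq L_K$ when $F\subset K$.

\subsection{Proof of Corollaries~\ref{structure} and~\ref{equiv}}
Put $B_1=\max(2,2B/c)$. Theorem~\ref{main} gives
\begin{equation}\label{factor}
(2L_{K_i})^{r(K_i)-r(K_{i-1})}\leq B_1^n\qquad(1\leq i\leq h).
\end{equation}
Suppose $2L_K>B_1^8$ and let $F=K_{h-1}$. Then
\[
r(K)-r(F)\leq n\log B_1/\log(2L_K)<n/8.
\]
This difference is at least $n/2-n/3$ if $[K:F]\geq3$, and at least $n/2$ if $K$ is totally real. So $K/F$ is quadratic and $K$ is not totally real.

The difference now counts the archimedean places of $F$ which split in $K$, and these include the complex ones. Hence $r(F)+1>3n/8$. If $F\neq\Q$, then $r(K_{h-2})+1\leq n/4$, and~\eqref{factor} with $i=h-1$ gives $2L_F\leq B_1^8$. This proves Corollary~\ref{structure} and one direction of Corollary~\ref{equiv}. The other direction is the classical bound $R_K\leq C^n|d_K|$, see~\cite[Ch.~XVI, \S1]{La}. \qed

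\subsection{Proof of Corollary~\ref{octic}}
The regulators of all fields with $|d_K|\leq d_0$ in the two signatures are computed and certified unconditionally in~\cite[\S2.4]{B3}. Their minima are the stated values and occur at the minimum discriminants. Both are smaller than $R_0$, so Theorem~\ref{small} applies. \qed

\section{Recalls on lattices and products of subspaces}\label{sRec}
The \emph{slope} of a Euclidean lattice $\Lambda$ is $(\log\det\Lambda)/\operatorname{rank}\Lambda$. The lattice is \emph{semistable} if no nonzero sublattice has smaller slope. Every lattice has a canonical filtration by primitive sublattices whose successive quotients are semistable with increasing slopes~\cite{Gr}. We repeat each of these slopes according to the rank of its quotient and obtain $\mu_1\leq\dots\leq\mu_\ell$, where $\ell=\operatorname{rank}\Lambda$. Their sum is $\log\det\Lambda$. A sublattice of rank $p$ has determinant at least $e^{p\mu_1}$, and a torsion-free quotient of rank $p$ has determinant at most $e^{p\mu_\ell}$.

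We need four results from the literature.
\begin{itemize}
\item[A)] \emph{A semistable lattice of rank $\ell$ and determinant $1$ has covering radius at most $C_0\sqrt\ell$, with $C_0\geq1$ absolute.} Regev and Stephens-Davidowitz~\cite[\S6]{RS} proved this bound with $C_0$ proportional to the supremum of the isotropic constants of symmetric convex bodies. Klartag and Lehec~\cite{KL} proved that this supremum is finite.
\item[B)] \emph{Let $V,W\subset K$ be nonzero $\Q$-subspaces, $VW$ the span of their products, and $F$ the field $\{x\in K:xVW\subset VW\}$. Then $\dim VW\geq\dim V+\dim W-\dim F$.} This is the linear Kneser theorem of Hou, Leung and Xiang~\cite{HLX}.
\item[C)] \emph{For a nonzero polynomial of degree at most $q$ over $\mathbb F_2$ in $k$ variables, the orders of vanishing at the points of $\mathbb F_2^k$ have average at most $q/2$}~\cite[Lemma~8]{DKSS}.
\item[D)] \emph{If $N\geq k\geq1$, then $N$ real polynomials of degree at most $2$ take at most $(16eN/k)^k$ sign patterns in $\{-,0,+\}^N$ on $\R^k$.} This is a form of Warren's theorem, see~\cite[\S5]{Al}.
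\end{itemize}

\begin{lemma}\label{lattice}
Let $\Lambda$ have rank $\ell\leq n$.
\begin{itemize}
\item[a)] If $\mu_\ell\leq s$, its covering radius is at most $C_0\sqrt n\,e^s$.
\item[b)] If $\mu_1\geq s$, it has at most $e^{Cn}$ points of norm at most $\sqrt n\,e^s$.
\end{itemize}
\end{lemma}
\begin{proof}
The squared covering radius is at most the sum of those of the quotients in any filtration, so a) follows from A).

For b), assume $s=0$. Split $\Lambda\otimes\R$ orthogonally along the canonical filtration and rescale each summand so that its quotient lattice has slope $0$. This map is a contraction. The image of $\Lambda$ has determinant $1$ and covering radius at most $C_0\sqrt n$. So the images of the points to be counted have disjoint Voronoi cells of volume $1$ inside a ball of radius $(1+C_0)\sqrt n$. Finally, a ball of radius $t$ has volume at most $e^{\pi t^2}$ in any dimension.
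\end{proof}

Call a subspace of $K$ \emph{generating} if the ratios of its nonzero elements generate $K$.

\begin{lemma}\label{kneser}
Let $V,W\subset K$ be nonzero subspaces. If $V$ is generating, then $VW=K$ or $\dim VW\geq\dim W+\frac12\dim V$. For arbitrary $V$, if $\dim V+\dim W>n$, then $VW=K$.
\end{lemma}
\begin{proof}
If $VW\neq K$, the field $F$ in B) is proper, so $\dim VF\geq2\dim F$. Apply B) to $VF$ and $W$, whose product is $VW$. For the second claim, if $x\neq0$ is orthogonal to $VW$ for the trace form, then $xV$ is orthogonal to $W$, so $\dim V+\dim W\leq n$.
\end{proof}

\section{The canonical filtration of the ring of integers}\label{sFil}
Write $L=L_K$ and $U(m)=U_K(m)$. With the norm $\|x\|^2=\sum_\sigma|\sigma x|^2$ on $K\otimes\R$, the slopes of $\OK$ have sum $nL/2$. Let $\Lambda_s$ be the member of the canonical filtration which contains exactly the slopes $\leq s$. Put $V_s=\Q\Lambda_s$ and $k(s)=\dim V_s$. The slopes of $\OK/\Lambda_s$ are larger than $s$.

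Let $a\in\OK$, and suppose that the map $\phi_a\colon\Lambda_t\to\OK/\Lambda_z$ given by multiplication by $a$ has rank $p\geq1$. Its image is a sublattice of $\OK/\Lambda_z$, and it is obtained from a quotient of $\Lambda_t$ by a linear map. The singular values of multiplication by $a$ are the numbers $|\sigma a|$. Comparing determinants, we get
\begin{equation}\label{det}
e^{pz}<e^{pt}\cdot(\text{product of the $p$ largest }|\sigma a|)\leq e^{pt}\big(\|a\|^2/p\big)^{p/2}.
\end{equation}
The first inequality shows that
\begin{equation}\label{unitshift}
\epsi V_t\subset V_{t+m}\qquad\text{for }\epsi\in U(m).
\end{equation}

We would like to have $V_sV_t\subset V_{s+t+C}$. The bounds of Bost and Chen for slopes of tensor products~\cite{BC} give this with $C$ of order $\log n$, which would bring back the term $\log n$ of~\eqref{known}. We prove instead that the inclusion holds up to a small proportion of the dimensions.

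\begin{proposition}\label{product}
Let $s,t\in\R$, $0<\delta\leq1$ and $z=s+t+\frac12\log(1/\delta)+\log(3C_0)$. There is a subspace $W\subset V_t$ with
\[
\dim W>k(t)-\delta n,\qquad\dim V_sW<k(z)+\delta n .
\]
\end{proposition}
\begin{proof}
Let $q$ be the largest rank of $\phi_a\colon V_t\to K/V_z$ for $a\in V_s$. We claim that $q<\delta n$, and we may assume $q\geq1$.

Choose a nonzero $q\times q$ minor of $\phi_a$, seen as a polynomial in the coordinates of $a$ in a basis of $\Lambda_s$. Rescale it to a polynomial $P$ with coprime integer coefficients. By C), there is a class in $\Lambda_s/2\Lambda_s$ at which $P\bmod2$ vanishes to order at most $q/2$. By Lemma~\ref{lattice}, this class contains an element $a$ with $\|a\|\leq2C_0\sqrt n\,e^s$.

If $\phi_a$ has rank $p$, then $P$ vanishes at $a$ to order at least $q-p$, and so does $P\bmod 2$. Hence $p\geq q/2$. Now~\eqref{det} gives
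\[
z<s+t+\log(2C_0)+\tfrac12\log(n/p),
\]
that is, $p<\frac49\delta n$. The claim follows.

We conclude with an argument of Flanders~\cite{Fl}. Let $\phi_{a_0}$ have rank $q$ and let $W$ be its kernel. For every $b\in V_s$ we have $\phi_b(W)\subset\operatorname{im}\phi_{a_0}$, since otherwise $\phi_{a_0+\lambda b}$ would have rank larger than $q$ for small rational $\lambda\neq0$. Therefore $\dim V_sW\leq k(z)+q$.
\end{proof}

Combined with Lemma~\ref{kneser}, this forces the filtration to grow at least linearly. The linear Kneser theorem has been applied to the successive minima of orders by Vemulapalli~\cite{Ve}; here it replaces the Vandermonde determinant in Remak's argument.

\begin{proposition}\label{growth}
If $s\geq1$, $V_s$ is generating and $\theta=k(s)/n$, then
\[
L\leq C\theta^{-1}\big(s+\log\theta^{-1}\big).
\]
\end{proposition}
\begin{proof}
Put $\Delta=s+\frac12\log(8/\theta)+\log(3C_0)$. For $t\geq s$, apply Proposition~\ref{product} with $\delta=\theta/8$. The space $W$ is nonzero, so Lemma~\ref{kneser} gives
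\[
k(t+\Delta)>\tfrac78n\qquad\text{or}\qquad k(t+\Delta)>k(t)+\tfrac14\theta n .
\]
Iterating from $t=s$, we find $t\leq s+5\Delta/\theta$ with $k(t)>\frac78n$.

Now apply Proposition~\ref{product} to the pair $(t,t)$ with $\delta=j/(2n)$, where $1\leq j\leq n$. Since $\dim V_t+\dim W>n$, we have $V_tW=K$, and so $k(z)>n-j$. This means that
\[
\mu_{n+1-j}\leq2t+\log(3C_0)+\tfrac12\log(2n/j).
\]
Summing over $j$ gives $L/2\leq2t+C$.
\end{proof}

\begin{lemma}\label{dimension}
If $U(m)$ generates $K$ and $s\geq\max(m,\log L,1)$, then $k(s)\leq Cns/L$.
\end{lemma}
\begin{proof}
We may assume that $V_s$ contains some $\alpha\neq0$. By~\eqref{unitshift}, $V_{2s}$ contains $\alpha U(m)$, so it is generating. Put $\theta=k(2s)/n$. Either $\theta\leq1/L$, or $\log\theta^{-1}\leq s$ and Proposition~\ref{growth} gives $\theta\leq Cs/L$.
\end{proof}

\section{Proof of Theorems~\ref{main} and~\ref{units}}\label{sMain}
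We write $|\cdot|_v$ for the ordinary absolute value at an archimedean place $v$. We repeatedly use the following remark: distinct elements of $U(m)$ are incongruent modulo $a\OK$ if $a>2e^m$ is a rational integer. Indeed, an algebraic integer whose conjugates all have absolute value less than $1$ is zero.

\begin{lemma}\label{bottom}
If $L\geq36$ and $U(\sqrt L)$ generates $K$, then $|U(\sqrt L)|\leq e^{Cn}$.
\end{lemma}
\begin{proof}
Let $m=\sqrt L$. By Lemma~\ref{lattice} applied to $\OK/\Lambda_m$, the set $U(m)$ meets at most $e^{Cn}$ cosets of $\Lambda_m$. By the remark, each coset contains at most $(2e^m+1)^{k(m)}$ of its elements. By Lemma~\ref{dimension} this number is at most $\exp(Cnm^2/L)=e^{Cn}$.
\end{proof}

To pass from $\sqrt L$ to $L$ we halve $m$ repeatedly. A loss of $e^{Cn}$ at each step would be too large, so the point of the next proposition is that its exponents are summable.

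\begin{proposition}\label{halving}
Suppose that $L\geq36$, $\sqrt L\leq m\leq L$ and $U(m)$ generates $K$. Then $U(m)$ is covered by at most $\exp\big(Cn(m/L)^{1/4}\big)$ sets $\epsi\,U(m/2)$ with $\epsi\in\OK^*$.
\end{proposition}
\begin{proof}
Put $T=\lceil\sqrt{L/m}\rceil$, $s=4mT$ and $k=k(s)$. Lemma~\ref{dimension} gives $k\leq Cn\sqrt{m/L}$. Let $\pi$ be the orthogonal projection with kernel $V_s\otimes\R$, and put $\eta=\sqrt n\,e^{-2m}$. Choose a maximal subset $S\subset U(m)$ such that $\|\pi(x-x')\|>\eta$ for distinct $x,x'\in S$.

\emph{Step 1: the set $S$ is small.} Let $a=\lceil2e^{3m}\rceil+1$, so that $a\leq e^{4m}$. Consider the algebraic integers
\[
x_0+ax_1+\dots+a^{T-1}x_{T-1},\qquad x_i\in S.
\]
They have norm at most $\sqrt n\,a^T\leq\sqrt n\,e^s$. Their images under $\pi$ are distinct. Indeed, if $j$ is the last index at which two sequences differ, that term contributes more than $a^j\eta$ to the projected difference, while the earlier terms contribute at most $2\sqrt n\,e^ma^j/(a-1)\leq a^j\eta$. Lemma~\ref{lattice} applied to $\OK/\Lambda_s$ gives $|S|^T\leq e^{Cn}$, so
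\[
|S|\leq\exp\big(Cn\sqrt{m/L}\big).
\]

\emph{Step 2: labelling the units.} By maximality, each $\epsi\in U(m)$ can be written as $y+\xi$, with $y\in x+V_s\otimes\R$ for some $x\in S$ and $\|\xi\|\leq\eta$. Call $v$ \emph{exceptional} for $\epsi$ if $|\xi|_v>\frac12e^{-m}$. There are at most $\beta n$ such places, where $\beta=4e^{-2m}$. At any other place
\begin{equation}\label{close}
\big|\log|y|_v-\log|\epsi|_v\big|\leq\log2\leq m/8,
\end{equation}
because $m\geq6$. We label $\epsi$ with
\begin{itemize}
\item[i)] the element $x$;
\item[ii)] the signs of $|y|_v^2-e^{jm/2}$, for all $v$ and all integers $-5\leq j\leq5$;
\item[iii)] the set of exceptional places, and the integer $\lfloor2\log|\epsi|_v/m\rfloor\in[-2,2]$ at each of them.
\end{itemize}
At a non-exceptional place, ii) locates $\log|y|_v$ in an interval of length $m/4$. By~\eqref{close} and iii), two units with the same label have their quotient in $U(m/2)$.

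\emph{Step 3: counting the labels.} For fixed $x$, the expressions in ii) are at most $11n$ quadratic polynomials on a real affine space of dimension $k$. There is one sign pattern if $k=0$. Otherwise D) bounds the number of patterns by
\[
(176en/k)^k\leq\exp\big(C\sqrt{kn}\big)\leq\exp\big(Cn(m/L)^{1/4}\big).
\]
The number of choices in iii) is at most
\[
\sum_{j\leq\beta n}\binom nj5^j\leq\beta^{-\beta n}(1+5\beta)^n\leq\exp\big(6n\sqrt\beta\big),
\]
and $\sqrt\beta=2e^{-m}\leq2/m\leq2m/L$. Together with Step 1, this proves the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{units}}
If $L<36$, the remark above gives $|U(L)|\leq(2e^{36}+1)^n$, and we take $F=\Q$. Otherwise put $m_j=2^{-j}L$. Let $J\geq0$ be the least index such that $m_J<\sqrt L$ or $U(m_J)$ does not generate $K$. Proposition~\ref{halving} applies to $m_0,\dots,m_{J-1}$. Since $\sum_j2^{-j/4}$ converges, $U(L)$ is covered by at most $e^{Cn}$ translates of $U(m_J)$.

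If $U(m_J)$ generates a proper subfield $F$, then $U(m_J)\subset U_F(L)$ and we are done. If not, $U(m_J)\subset U(\sqrt L)$ has at most $e^{Cn}$ elements by Lemma~\ref{bottom}, and we take $F=\Q$. \qed

\subsection{Proof of Theorem~\ref{main}}
Let $N_K(m)=|U_K(m)|/w_K$. This is the number of points of the lattice $\{(\log|\epsi|_v)_v:\epsi\in\OK^*\}$ with sup norm at most $m$. Put $Q_K=L_K^{r(K)}/N_K(L_K)$ and $Q_\Q=1$.

Dirichlet's lattice $\{([K_v:\R]\log|\epsi|_v)_v\}$ has covolume $\sqrt{r+1}\,R_K$ in its hyperplane. This hyperplane cuts $[-m/2,m/2]^{r+1}$ in a set of volume at least $m^r$~\cite{Va}. Some translate of this set contains at least $m^r/(\sqrt{r+1}\,R_K)$ lattice points, and their differences come from $U_K(m)$. Hence
\[
R_K\geq Q_K/\sqrt{r+1}.
\]

Let $F$ be given by Theorem~\ref{units}, so that $N_K(L_K)\leq C^nN_F(L_K)$. Suppose $F\neq\Q$. In a normed space of dimension $r(F)$, any subset of a ball of radius $L_K$ is covered by at most $(3L_K/L_F)^{r(F)}$ balls of radius $L_F$ centred at its own points. Thus $N_F(L_K)\leq(3L_K/L_F)^{r(F)}N_F(L_F)$. Whether or not $F=\Q$, we obtain
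\[
Q_K\geq(3C)^{-n}L_K^{\,r(K)-r(F)}Q_F .
\]
We repeat the argument with $F$ in place of $K$. The degrees in the resulting chain have sum at most $2n$. Therefore, for some absolute $0<c<1$,
\[
R_K\geq c^n\prod_{i=1}^h(2L_{K_i})^{r(K_i)-r(K_{i-1})}.
\]
All the bases exceed $1$ and the last exponent is at least $r-\rho$, so the first two claims follow. For the third, the case $r=0$ is trivial. Otherwise $n\leq4r$, and we replace $c$ with $c^4$. \qed

\section{Proof of Theorem~\ref{sharp}}\label{sSharp}
Choose distinct monic polynomials $f_0,\dots,f_r\in\Z[x]$, of which $r_1$ are linear and $r_2$ are quadratic without real roots. Do this so that the coefficient of $x^{n-1}$ in $f=f_0\cdots f_r$ is $1$. Put $n_j=\deg f_j$.

The polynomial $f$ is indecomposable over $\Q$. Suppose $f=g\circ h$ with $g,h$ monic of degree at least $2$ and $h(0)=0$. If $\beta$ is a root of $g$, then $h-\beta$ divides $f$, so $h\in\Z[x]$. But then the coefficient of $x^{n-1}$ in $f$ is divisible by $\deg g$, a contradiction.

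By L\"uroth's theorem, the Galois group of $tf(x)-1$ over $\Q(t)$ is primitive. Only $O(X^{1/2}\log X)$ integers $1\le t\leq X$ give a smaller group on specialization~\cite[\S3.4]{Se}. So, for infinitely many primes $p$, a root $\alpha$ of $pf(x)=1$ generates a primitive field $K$ of degree $n$.

For a valuation $\nu$ above $p$ we have $\nu(\alpha)=-\nu(p)/n$ and $\nu(f_j(\alpha))=n_j\nu(\alpha)$. Thus $p$ is totally ramified, $p^{n-1}\mid d_K$, and $\log p\leq2L_K$. At all other primes $\alpha$ is integral and each $f_j(\alpha)$ is a unit. Hence the numbers
\[
\epsi_j=f_j(\alpha)^{n_0}f_0(\alpha)^{-n_j}\qquad(1\leq j\leq r)
\]
are units of $\OK$.

As $p\to\infty$, the conjugates of $\alpha$ tend to the roots of $f$. So $K$ has signature $(r_1,r_2)$, and its places can be numbered so that $\log|f_j(\alpha)|_{v_i}=-\delta_{ij}\log p+O(1)$. Computing the regulator of the $\epsi_j$, we find
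\[
R_K\leq(1+o(1))\prod_{j=1}^r(n_0n_j\log p)\leq(1+o(1))(8L_K)^r .\qed
\]

\section{Proof of Theorem~\ref{small}}\label{sSmall}
\subsection{An analytic bound for large discriminants}
For real $b$ and $u$, put
\[
\Gamma_*(s)=\big(\tfrac12\pi^{-s/2}\Gamma(s/2)\big)^{r_1}\big((2\pi)^{-s}\Gamma(s)\big)^{r_2},\qquad
G(u)=\frac1{2\pi i}\int_{2-i\infty}^{2+i\infty}\Gamma_*(s)e^{-su}\,ds,
\]
\[
\kappa(u)=-G'(u)/G(u),\qquad H_b(u)=-G'(u)-bG(u)=G(u)(\kappa(u)-b).
\]
The function $G$ is the convolution of $r_1$ copies of $\exp(-\pi e^{2u})$ and $r_2$ copies of $\exp(-2\pi e^u)$. It is therefore positive and log-concave, and $\kappa$ is nondecreasing. Friedman's function $g_{r_1,r_2}(x)$, used in~\cite{ADF,BM2}, equals $H_{1/2}(\frac12\log x)$.

\begin{proposition}\label{analytic}
Let $0<\tau<1$ and $u+u'=-\log|d_K|$. If $\kappa(u)\geq1-\tau$ and $\kappa(u')\geq\tau$, then
\[
\frac{R_K}{w_K}\geq\frac{H_{1-\tau}(u)}{1-\tau+\tau e^{(u'-u)/2}} .
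\]
\end{proposition}
\begin{proof}
Let $Z(s)$ and $Z^*(s)$ be $\Gamma_*(s)$ times the partial zeta functions of the principal class and of the class of the different. Hecke's functional equation reads $Z(s)=|d_K|^{1/2-s}Z^*(1-s)$. The only poles of $Z$ are $0$ and $1$, with residues $-R_K/w_K$ and $|d_K|^{-1/2}R_K/w_K$.

Integrate $(s-1+\tau)Z(s)e^{-su}$ on $\operatorname{Re}s=2$ and move the line to $\operatorname{Re}s=-1$. With $E=|d_K|^{-1/2}e^{-u}=e^{(u'-u)/2}$, this gives
\[
\frac{R_K}{w_K}(1-\tau+\tau E)=\sum_{\mathfrak a}H_{1-\tau}(u+\log N\mathfrak a)+E\sum_{\mathfrak b}H_\tau(u'+\log N\mathfrak b),
\]
where $\mathfrak a$ and $\mathfrak b$ run over the integral ideals of the two classes. All terms are nonnegative because $\kappa$ is nondecreasing. We keep only $\mathfrak a=\OK$.
\end{proof}

The choice $\tau=\frac12$, $u=u'$ is Friedman's bound~\cite{Fr}. The limit $\tau\to0$ is a bound independent of $d_K$, of the kind found by Zimmert~\cite{Zi} and Skoruppa~\cite{Sk}. We need intermediate values of $\tau$. To recognize the admissible ones, let $\gamma$ be Euler's constant and put
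\[
\mu=-\tfrac{r_1}2(\gamma+\log\pi)-r_2(\gamma+\log2\pi),\qquad \omega=\pi^2\big(\tfrac{r_1}{24}+\tfrac{r_2}6\big).
\]

\begin{lemma}\label{kappa}
If $r\geq2$ and $A=\mu-u>0$, then
\[
\frac r{A+(r-1)\omega/A}\leq\kappa(u)\leq\frac rA .
\]
\end{lemma}
\begin{proof}
Let $X$ be exponentially distributed with mean $1$. Let $Y$ be an independent sum of $r_1$ copies of $\frac12\log(X/\pi)$ and $r_2$ copies of $\log(X/2\pi)$. Then $\Phi(s)=\mathbb E\,e^{sY}=s^{r+1}\Gamma_*(s)$. The nonincreasing functions $G_j(u)=\mathbb E(Y-u)_+^j/j!$ satisfy $\int_\R G_j(u)e^{su}du=\Phi(s)/s^{j+1}$. So $G=G_r$ and $G_j'=-G_{j-1}$.

Gauss's formula for $\Gamma'/\Gamma$ gives
\[
\frac{\Phi'}{\Phi}(s)=\mu+\int_0^\infty(1-e^{-sz})\chi(z)\,dz,\qquad\chi(z)=\frac{r_1}{e^{2z}-1}+\frac{r_2}{e^z-1},
\]
and $\int_0^\infty z\chi(z)\,dz=\omega$. Differentiating $\Phi(s)/s^j$ and inverting the transform, we get
\[
jG_j(u)=AG_{j-1}(u)+\int_0^\infty\big(G_{j-1}(u)-G_{j-1}(u+z)\big)\chi(z)\,dz\qquad(j\geq1).
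\]
The integral is nonnegative, so $jG_j\geq AG_{j-1}$. For $j=r$, the convexity of $G_{r-1}$ bounds the integral by $\omega G_{r-2}\leq(r-1)\omega G_{r-1}/A$. Since $\kappa=G_{r-1}/G_r$, both inequalities follow.
\end{proof}

\subsection{A first bound for the discriminant}
From now on $K$ has one of the six signatures and $R_K\leq R_0$. In particular $w_K=2$. Let $\gamma_r$ be Hermite's constant, so that $\gamma_r^r=4,8,\frac{64}3,64$ for $r=4,5,6,7$. Put
\[
M=n^{-1/2}\Big(R_0\sqrt{\gamma_r^r\,n\,2^{-r_2}}\Big)^{1/r},\qquad u_0=-\tfrac12\log d_0,\qquad u_1=\mu-r_1\log2+1 .
\]
Table~\ref{tab} collects the numerical values we need. The column $M$ is rounded up, and $D$ is an upper bound for $n\log n+n\sqrt{(n^2-1)/3}\,M$. The last three columns are lower bounds, proved in Section~\ref{sNum}, and all of them exceed $R_0$.

\begin{table}[ht]
\[
\begin{array}{c|cccccc}
(r_1,r_2)&M&D&u_1&4H_{1/2}(u_0)&2H_{3/5}(u_1)&2H_{4/5}(u_1)/0.81\\ \hline
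(2,3)&0.410&31.7&-9.353\ldots&0.930&1.56&1.05\\
(4,2)&0.561&37.2&-10.046\ldots&2.59&4.55&2.99\\
(1,4)&0.343&35.7&-10.214\ldots&0.749&1.14&0.76\\
(3,3)&0.482&42.2&-10.907\ldots&2.11&3.33&2.19\\
(5,2)&0.626&48.9&-11.600\ldots&6.38&9.84&6.38\\
(7,1)&0.756&54.9&-12.293\ldots&18.4&29.2&18.7
\end{array}
\]
\caption{}\label{tab}
\end{table}

\begin{lemma}\label{remak}
We have $\log|d_K|\leq D$.
\end{lemma}
\begin{proof}
We follow the method of~\cite{ADF}, using the length $\ell(\epsi)=(\frac1n\sum_\sigma\log^2|\sigma\epsi|)^{1/2}$, which does not depend on the field containing $\epsi$. Suppose $[F(\epsi):F]=q$. Over each embedding of $F$, order the conjugates of $\epsi$ by increasing absolute value. Remak's estimate bounds the logarithm of their discriminant by $q\log q+\sum_j2(j-1)\log|\epsi_j|$. Summing and using $\sum_\sigma\log|\sigma\epsi|=0$ and Cauchy--Schwarz, we get
\begin{equation}\label{step}
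L_{F(\epsi)}\leq L_F+\log q+\sqrt{(q^2-1)/3}\;\ell(\epsi).
\end{equation}

For the norm $\sqrt n\,\ell$, the unit lattice has covolume $R_K\sqrt{n2^{-r_2}}$. So its successive minima $\ell_j=\ell(\eta_j)$ satisfy $\ell_1\cdots\ell_r\leq M^r$. With $x=M/\ell_1\geq1$, this gives
\[
\ell_j\leq Mx^{(j-1)/(r-j+1)}.
\]
Adjoin $\eta_1,\eta_2,\dots$ in turn, and let $\Sigma$ be the sum of the last terms of~\eqref{step} over the proper steps. We must show that $\Sigma\leq\sqrt{(n^2-1)/3}\,M$. This is clear if $F=\Q(\eta_1)$ equals $K$.

Otherwise $F$ has degree at most $4$ and has a real place. The Mahler measure of $\eta_1$ is then at least $1.3247$, so $\ell_1>0.1405$. If $F$ is totally real, then $\ell_1\geq\log\frac{1+\sqrt5}2>0.48$ (see~\cite[Proposition~6]{BM2}). There are three cases.
\begin{itemize}
\item $n=8$ and $F$ has signature $(2,1)$. Then $x\leq4$ and $K=F(\eta_j)$ with $j\leq3$. So $\Sigma\leq(\sqrt5/x+x)M<\sqrt{21}\,M$.
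\item $n=8$ and $F$ is totally real. Then $M>0.48$, so $K$ has signature $(4,2)$ and $x<1.17$. Proper subfields have unit rank at most $3$, so $\eta_1,\dots,\eta_4$ generate $K$. Hence $\Sigma\leq(1+\sqrt5)x^{3/2}M<\sqrt{21}\,M$.
\item $n=9$ and $F$ is cubic. Then $K=F(\eta_j)$, with $j=2$ and $x<6$ if $F$ is complex, and with $j\leq3$ and $x<2$ if $F$ is totally real. In both cases $\ell_j<2M$, so $\Sigma<3\sqrt{8/3}\,M<\sqrt{80/3}\,M$. \qedhere
\end{itemize}
\end{proof}

\subsection{Conclusion}
Suppose $|d_K|>d_0$. We show that $R_K>R_0$ in each of three ranges.

\emph{Range 1: $-2u_0<\log|d_K|\leq-2u_1$.} A field of degree $N$ with $N_1$ real places satisfies Poitou's bound~\cite{Poi}
\[
\log\rd\geq\gamma+\log4\pi+N_1/N-8.32N^{-2/3}.
\]
If $K$ had class number at least $3$, this bound for its Hilbert class field would give $\log|d_K|>16.86+r_1$ for $n=8$, and $\log|d_K|>19.65+r_1$ for $n=9$. These numbers exceed $-2u_1$. So the class number is at most $2$, and the different, whose class is a square, is principal.

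The two sums in the proof of Proposition~\ref{analytic} then coincide for $\tau=\frac12$ and $u=u'$. This gives $R_K\geq4H_{1/2}(-\frac12\log|d_K|)$ whenever the right side is positive. The function $H_{1/2}$ is unimodal (see~\cite[\S2.2]{B3}), so it is enough to check the endpoints. There we have $4H_{1/2}(u_0)>R_0$ and $4H_{1/2}(u_1)\geq4H_{3/5}(u_1)>R_0$.

\emph{Range 2: $-2u_1\leq\log|d_K|\leq6-2u_1$.} Take $u=u_1$ and $\tau=\frac25$, so that $u_1-6\leq u'\leq u_1$. Lemma~\ref{kappa} with $A=r_1\log2+5$ gives $\kappa(u')\geq\kappa(u_1-6)\geq\frac25$ in all six signatures. Also $\kappa(u_1)>\frac35$, since $H_{3/5}(u_1)>0$. Proposition~\ref{analytic} yields $R_K\geq2H_{3/5}(u_1)>R_0$.

\emph{Range 3: $6-2u_1\leq\log|d_K|\leq D$.} Take $u=u_1$ and $\tau=\frac15$. Apply Lemma~\ref{kappa} with $A=D+\mu+u_1$, which is $D-18.320\ldots$ for $n=8$ and $D-20.735\ldots$ for $n=9$. In all six signatures $A+(r-1)\omega/A\leq5r$; the closest case is $(7,1)$, where the left side is $34.95\ldots$. So $\kappa(u')\geq\frac15$. Also $\kappa(u_1)>\frac45$, since $H_{4/5}(u_1)>0$. As $e^{(u'-u)/2}\leq e^{-3}<0.05$, we obtain $R_K\geq2H_{4/5}(u_1)/0.81>R_0$.

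By Lemma~\ref{remak}, these ranges cover all possibilities. \qed

\section{Technical and computational remarks}\label{sNum}
The lower bounds in Table~\ref{tab} require only four values of $\Gamma_*$ besides $\Gamma_*(1)$. Let $u\in\{u_0,u_1\}$ and $\frac12\leq b<1$. Poisson summation applied to $f(x)=e^xH_b(x)$ gives
\[
\sum_{j\in\Z}f(u+4\pi j)=\frac1{4\pi}\sum_{k\in\Z}\big(1-b+\tfrac{ik}2\big)\Gamma_*\big(1+\tfrac{ik}2\big)e^{-iku/2}.
\]
The unwanted terms are controlled as follows.
\begin{itemize}
\item The terms with $j<0$ are nonpositive, because Lemma~\ref{kappa} gives $\kappa(u-4\pi)\leq\frac12$ in all our cases.
\item For $j>0$ we use $H_b\leq G_{r-1}$. This function is nonincreasing and $\int_\R G_{r-1}(x)e^{3x}dx=3\Gamma_*(3)$, so $G_{r-1}(x)\leq9\Gamma_*(3)e^{-3x}$. These terms contribute less than $10^{-5}\,\Gamma_*(1)/2\pi$.
\item The terms with $|k|\geq5$ contribute less than $7\cdot10^{-5}\,\Gamma_*(1)/2\pi$, as follows from
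\[
\Big|\frac{\Gamma_*(1+it)}{\Gamma_*(1)}\Big|=\Big(\cosh\frac{\pi t}2\Big)^{-r_1/2}\Big(\frac{\pi t}{\sinh\pi t}\Big)^{r_2/2}.
\]
\end{itemize}
Therefore
\[
H_b(u)\geq\frac{\Gamma_*(1)e^{-u}}{2\pi}\bigg(\frac{1-b}2+\operatorname{Re}\sum_{k=1}^4\big(1-b+\tfrac{ik}2\big)\frac{\Gamma_*(1+ik/2)}{\Gamma_*(1)}e^{-iku/2}-10^{-4}\bigg).
\]
The table lists the values given by the right side, rounded down. As a check, the first two entries for $4H_{1/2}(u_0)$ lie just below the values $0.93299\ldots$ and $2.60466\ldots$ reported in~\cite{B3}.

\section{Final remarks on the results}\label{sFin}
Theorems~\ref{main} and~\ref{sharp} determine the correct form of Remak's inequality for primitive fields, up to an absolute constant per unit of rank. We have not computed $c$, and our proof would give a value too small for numerical use. For imprimitive fields we do not claim that the exponent $r-\rho$ is always optimal.

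In degree $9$, Theorem~\ref{small} shows that the fields of signature $(1,4)$ with $R_K\leq0.74$, and those of signature $(3,3)$ with $R_K\leq2.1$, all belong to the tables of~\cite{B2}. We have not computed the regulators in those tables.

In signature $(7,1)$, the field of discriminant $-1904081383$ given in~\cite[\S8]{BM2} has regulator about $18.0874$. So the smallest regulator in this signature is attained by a field with $|d_K|\leq2.3\cdot10^9$, whereas the bound obtained in~\cite{BM2} is $|d_K|\leq e^{47.34}$. What is still missing, here and in signature $(5,2)$, is a complete table of fields up to $d_0$.

\end{document}
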